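# The Complexity of Computing a Correlated Equilibrium in General Compact Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of finding one exact correlated equilibrium (CE) of a compactly represented game in which each player has polynomially many actions. It is known to be tractable when expected utilities can be computed efficiently. We determine its complexity without that assumption. The problem is in PPADS for every representation whose pure-strategy payoffs can be evaluated efficiently. It is PPADS-complete, and so at least as hard as finding a Nash equilibrium of a bimatrix game, for weighted congestion games with two strategies per player and nondecreasing costs made of two linear pieces. The same holds for Boolean games. If the equilibrium may be described implicitly, the problem remains as hard as every decision problem solvable with a PPADS oracle. We also show that a randomized algorithm needs $2^{\Omega(n)}$ payoff queries, even with payoffs in $\{0,1\}$, bounded error and no charge for the output. This answers two open problems of Hart and Nisan (2018). On the positive side, we give a randomized algorithm for all such representations that meets every incentive constraint up to *relative* error $\varepsilon$, in time polynomial in the input size and $1/\varepsilon$.

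## 1 Introduction

Correlated equilibrium (CE), due to Aumann (1974), is usually regarded as the computationally easy relative of Nash equilibrium. The CEs of a game are the solutions of a system of linear inequalities, so one can be found in time polynomial in the normal form. Games with many players, however, are given in compact representations, and then the system has exponentially many variables.

Jiang and Leyton-Brown (2011) gave a framework for optimizing over CEs that covers all compact representations. They asked how much incentive constraints add to the difficulty of an optimization problem. The most basic form of this question has no objective at all: how hard is it just to satisfy the incentive constraints? This is the *sample CE problem*.

The known answer is conditional. Papadimitriou and Roughgarden (2008), and in exact form Jiang and Leyton-Brown (2015), solve the problem in polynomial time under two hypotheses. The first is *polynomial type*: there are polynomially many players and actions. The second is the *polynomial expectation property*: expected utilities under product distributions can be computed in polynomial time. Anagnostides et al. (2026a, 2026b) recently showed that the first hypothesis is needed. They proved PPAD-hardness, for any prescribed polynomial support bound, in games whose strategy sets are polytopes. The second hypothesis fails in standard models. In a weighted congestion game, for example, computing an expected cost can amount to counting knapsack solutions.

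Without the second hypothesis, the known results concern black-box access to payoffs. Regret-based procedures find a CE with small additive error (Hart and Mas-Colell, 2000). An exact CE needs exponentially many queries, both deterministically (Babichenko and Barman, 2015) and with randomization (Hart and Nisan, 2018). These bounds do not apply to an algorithm that can read the representation, and we know of no earlier hardness result for a representation of polynomial type. The randomized bound also uses exponentially large payoffs and charges for the support of the output. Hart and Nisan asked whether either feature can be removed (their Open Problems 2 and 3).

In this article we show that the sample CE problem is captured by the class PPADS. We first reduce it to the *deviation balance problem*, which is the separation problem of Jiang and Leyton-Brown (2011) with the welfare term deleted. We then interpret that problem as a search in a flow network. This places the sample CE problem in PPADS for all compact representations (Theorem 1). A random walk on the same network finds a CE up to relative error $\varepsilon$ in fully polynomial expected time, using only pure-strategy payoffs (Theorem 2).

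Our main result is a matching lower bound. The problem is PPADS-complete for weighted congestion games in which each player has two strategies and each cost function is nondecreasing with at most two linear pieces (Theorem 3). With one linear piece the problem is in polynomial time. The hard instances contain no circuits, only weights, slopes and breakpoints. (Another circuit-free PPADS-complete problem, finding a Nash equilibrium of positive index, was recently identified by Kontogiannis et al. (2026).) Large numbers are not the source of the difficulty, since the same result holds for Boolean games, whose payoffs are 0 or 1 (Theorem 4).

These completeness results concern equilibria given as lists of profiles, with no bound on the length of the list. For other output formats, such as mixtures of product distributions, we prove a different statement. Any decision problem solvable with a PPADS oracle can be encoded so that one player announces the answer with probability one in *every* CE. The same idea gives an exponential query lower bound that settles both questions of Hart and Nisan at once (Theorem 5).

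Several ingredients are borrowed. The stationary distributions in Section 3 come from Hart and Schmeidler (1989), and the use of the ellipsoid method follows Papadimitriou and Roughgarden (2008) and Jiang and Leyton-Brown (2015). Reading the summed incentive constraints as a flow on the hypercube is the device of Hart and Nisan (2018). Our reduction also uses reversible computation (Bennett, 1973) and the digit encoding familiar from subset sum (Karp, 1972).

## 2 Problem Formulation

A game has players $p=1,\dots,n$, action sets $S_p$ of size at most $m$, pure profiles $s\in S=\prod_pS_p$, and rational utilities $u^p_s$. The benefit to $p$ of deviating to $j$ at $s$ is
$$\Delta^p_j(s)=u^p_{js_{-p}}-u^p_s .$$
By a *compact representation* we mean one of polynomial type in which $u^p_s$ can be computed in polynomial time from $p$ and $s$. We assume nothing about mixed strategies.

### 2.1 Correlated Equilibrium

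**Definition 1.** Let $0\le\varepsilon<1$. A distribution $x$ on $S$ is an *$\varepsilon$-relative CE* if for all $p$ and all $i,j\in S_p$,
$$\sum_{s:\,s_p=i}x_s\,\Delta^p_j(s)\;\le\;\varepsilon\sum_{s:\,s_p=i}x_s\,|\Delta^p_j(s)| .$$
For $\varepsilon=0$ it is a *correlated equilibrium*.

In a game with nonnegative costs, this implies that obeying a recommendation costs at most $\frac{1+\varepsilon}{1-\varepsilon}$ times as much as any deviation from it, in conditional expectation. Unlike an additive guarantee, this stays meaningful when costs range over many orders of magnitude.

The *sample CE problem* asks for a CE as a list of profiles with rational probabilities. There are at most $nm^2$ incentive constraints, so a basic solution has polynomial size, and it can be checked in polynomial time.

Our lower bounds use games with $S_p=\{0,1\}$. The *gain* of $p$ is $v_p(s)=u^p_{1s_{-p}}-u^p_{0s_{-p}}$, and any function that does not depend on $s_p$ can serve as a gain. The incentive constraints become
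$$\mathbb E[(1-s_p)v_p]\;\le\;0\;\le\;\mathbb E[s_pv_p]. \tag{1}$$
In these games CE and coarse correlated equilibrium coincide, so the lower bounds apply to both.

### 2.2 The Class PPADS

**Definition 2.** An instance of SINK is a pair of circuits $\mathrm{suc},\mathrm{pre}:\{0,1\}^k\to\{0,1\}^k$ with $\mathrm{pre}(0)=0\ne\mathrm{suc}(0)$. The task is to find a *sink*, meaning an $x$ with $\mathrm{pre}(\mathrm{suc}(x))\neq x$. PPADS is the class of total NP search problems that reduce to SINK.

PPADS contains PPAD, and the containment is strict relative to an oracle (Papadimitriou, 1994; Beame et al., 1998). It is closed under polynomial-time Turing reductions (Buss and Johnson, 2012).

**Definition 3.** An instance of SINK-LABEL is an instance of SINK together with a circuit $V:\{0,1\}^k\to\{0,1\}$. We are promised that $V$ takes the same value, the *label*, at all sinks. The task is to output the label.

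By the closure property, every decision problem solvable in polynomial time with a PPADS oracle reduces to SINK-LABEL. This covers simple stochastic games (Etessami and Yannakakis, 2010). It also covers each bit of the solution of an instance with a single sink, and such instances are hard under cryptographic assumptions (Bitansky et al., 2015).

## 3 The Deviation Balance Problem

Let $y\ge0$ assign a multiplier $y^p_{ij}$ to each incentive constraint. Define
$$G^\pm_y(s)=\sum_p\sum_{j\in S_p}y^p_{s_p,j}\,\max\{\pm\Delta^p_j(s),\,0\}.$$
The deviation-adjusted social welfare of Jiang and Leyton-Brown (2011) is the social welfare plus $G^-_y(s)-G^+_y(s)$.

**Definition 4.** The *$\varepsilon$-deviation balance problem* is the following: given a game and a rational $y\ge0$, find a profile $s$ with $G^+_y(s)\le(1+\varepsilon)G^-_y(s)$.

**Proposition 1.** *Given an oracle for the $\varepsilon$-deviation balance problem, an $\varepsilon$-relative CE can be computed in polynomial time.*

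*Proof.* Let $U^\varepsilon_s$ be the vector whose $(p,i,j)$ entry is $\mathbf 1[s_p=i]\,(\varepsilon|\Delta^p_j(s)|-\Delta^p_j(s))$. Consider the system
$$y\ge0,\qquad (U^\varepsilon_s)^Ty\le-1\quad\text{for all }s\in S .$$
For $y\ge0$, the oracle's answer $s$ satisfies $(U^\varepsilon_s)^Ty\ge(1+\varepsilon)G^-_y(s)-G^+_y(s)\ge0$, so it names a violated constraint.

Given a separation oracle and a bound on the encoding length of each inequality, the ellipsoid method decides feasibility in deterministic oracle-polynomial time (Grötschel et al., 1988, Theorem 6.4.1). Here it reports infeasibility after seeing a polynomial-size set $S'$ of profiles. The same run is valid for the subsystem indexed by $S'$, so that subsystem is infeasible too. By Farkas' lemma, some distribution $x$ on $S'$ has $\sum_sx_sU^\varepsilon_s\ge0$. We find it by linear programming. ∎

Earlier algorithms implement the oracle by computing conditional expectations. We replace those by local information.

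**Lemma 1.** *Given $y\ge0$, we can compute in polynomial time a product distribution $\pi$ with the following property. There is a nonnegative flow on a directed multigraph with vertex set $S$ such that*
$$\mathrm{out}(s)=\pi_sG^+_y(s),\qquad \mathrm{in}(s)=\pi_sG^-_y(s).$$
*At most $nm$ arcs leave each profile and at most $nm$ enter it. These arcs and their flows can be computed in polynomial time from $nm$ payoffs.*

*Proof.* Let $\pi^p$ be a stationary distribution of the Markov chain on $S_p$ with transition rates $y^p_{ij}$, and let $\pi=\prod_p\pi^p$. Stationarity means that $\sum_{i,j}\pi^p_iy^p_{ij}(f_j-f_i)=0$ for every vector $f$.

Fix $p$ and $s_{-p}$, and for $i\in S_p$ put
$$a^\pm_i=\pi_{is_{-p}}\sum_jy^p_{ij}\max\{\pm\Delta^p_j(is_{-p}),0\}.$$
Taking $f_i=u^p_{is_{-p}}$ shows that $\sum_ia^+_i=\sum_ia^-_i$. Call this sum $Z$. If $Z>0$, send $a^+_ia^-_j/Z$ from $is_{-p}$ to $js_{-p}$ for all $i,j$, with loops allowed. Then $a_i^+$ leaves $is_{-p}$ and $a^-_i$ enters it. Summing over $p$ gives the claim. ∎

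### 3.1 The Exact Problem

**Theorem 1.** *For every compact representation, the sample CE problem is in PPADS.*

*Proof.* By Proposition 1 and closure under Turing reductions, it suffices to reduce the $0$-deviation balance problem to SINK. Choose $s^0$ with $\pi_{s^0}>0$. We may assume that it is not a solution, so $\mathrm{out}(s^0)>\mathrm{in}(s^0)$.

The rational number $\mathrm{out}(s)-\mathrm{in}(s)$ is computable in polynomial time. So for some polynomial $K$ it is at least $2^{-K}$ whenever it is positive. Multiply each arc's flow by $nm2^K$ and round down, and let $\nu(s)$ be the resulting net outflow. Rounding lowers the outflow of a profile by less than $nm$, so $\mathrm{out}(s)>\mathrm{in}(s)$ implies $\nu(s)>0$. Hence $\nu(s^0)>0$. Moreover, any $s$ with $\nu(s)<0$ has $\mathrm{out}(s)\le\mathrm{in}(s)$ and $\mathrm{in}(s)>0$. Such an $s$ has $\pi_s>0$ and is a solution.

Split each integer flow into numbered unit tokens. At each profile, order the incoming tokens and the outgoing tokens lexicographically. Make the $r$-th outgoing token the successor of the $r$-th incoming token whenever both exist. Successors and predecessors are computable in polynomial time.

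The last token leaving $s^0$ has no predecessor, and a token with no successor enters a profile with $\nu<0$. If the former token has no successor, we are done. Otherwise name it $0$, and let $\mathrm{suc}$ and $\mathrm{pre}$ act as the identity wherever they are undefined. This is a SINK instance in which every sink is a token with no successor. ∎

### 3.2 The Relative Problem

**Theorem 2.** *There is a randomized algorithm that, given $\varepsilon>0$ and query access to the pure-strategy payoffs of a game, always outputs an $\varepsilon$-relative CE. Its expected running time is polynomial in $n$, $m$, $1/\varepsilon$ and the bit length of the payoffs.*

*Proof.* By Proposition 1 it suffices to solve the $\varepsilon$-deviation balance problem in polynomial expected time. Start at a profile $s^0$ with $\pi_{s^0}>0$. While the current profile is not a solution, follow an outgoing arc chosen with probability proportional to its flow. Every profile visited has $\pi_s>0$, so every non-solution visited has $\mathrm{out}(s)>(1+\varepsilon)\,\mathrm{in}(s)$.

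Assume that $s^0$ is not a solution. Let $q_t(s)$ be the probability that the walk is at $s$ after $t$ steps and does not stop there. We claim that
$$q_t(s)\le(1+\varepsilon)^{-t}\,\frac{\mathrm{out}(s)}{\mathrm{out}(s^0)} .$$
This holds for $t=0$. If it holds for $t$, then an arc with flow $\varphi$ is used in step $t+1$ with probability at most $(1+\varepsilon)^{-t}\varphi/\mathrm{out}(s^0)$. Summing over the arcs into a non-solution $s$, and using $\mathrm{in}(s)\le\mathrm{out}(s)/(1+\varepsilon)$, proves the claim for $t+1$.

Now $\sum_s\mathrm{out}(s)\le\max_sG^+_y(s)$, and both this maximum and $1/\mathrm{out}(s^0)$ are at most $2^{\mathrm{poly}}$. So the walk is still running after $t$ steps with probability at most $(1+\varepsilon)^{-t}2^{\mathrm{poly}}$. Its expected length is therefore $\mathrm{poly}/\varepsilon$. ∎

## 4 The Sample CE Problem for Specific Representations

We now show that Theorem 1 is tight. All games in this section have two actions per player. Define the *divergence* of a family of gains $v$ by
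$$\operatorname{div}v(s)=\sum_p(1-2s_p)\,v_p(s).$$
If $v_p(s)$ is viewed as a flow along a hypercube edge, from $s_p=0$ to $s_p=1$, this is the net outflow at $s$. By (1), every CE has $\mathbb E[\operatorname{div}v]\le0$. We will make the divergence positive everywhere except at profiles that encode sinks.

### 4.1 Games Built from Linear Tests

Let $A$ be an integer matrix with one column $A_p$ for each player. Write $\Lambda_b(s)=\mathbf 1[As=b]$, and let $As_{-p}=As-s_pA_p$.

**Definition 5.** A *test* is a triple $(p,b,\kappa)$ with $\kappa=\pm1$. It adds $\kappa\,\mathbf 1[As_{-p}=b]$ to the gain of $p$.

All tests share one matrix. This is what will allow a single weight per player.

**Proposition 2.** *Given a SINK instance and any circuit $V:\{0,1\}^k\to\{0,1\}$, we can compute the following in polynomial time: a matrix $A$ with $N\ge3$ columns and entries in $\{-5,\dots,5\}$, distinct vectors $b^0,b^1$ with entries in $\{0,\pm1\}$, and a list of tests. The resulting gains $\tau$ satisfy:*

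*(a) $\operatorname{div}\tau=\Lambda_0-\Lambda_{b^0}-\Lambda_{b^1}$.*

*(b) From any $s$ with $As=b^c$ we can read off a sink $x$ with $V(x)=c$.*

*(c) For each player $p$ there are two other, distinct players $p^+,p^-$ such that the forms $s_p-s_{p^+}$ and $s_{p^-}-s_p$ are rows of $A$.*

The proof is in Appendix A. We call these $N$ players *searchers* and put $E_c=\{s:As=b^c\}$.

To make the divergence strictly positive, we add a background flow toward the all-zero profile. Let $|s|$ be the number of ones in $s$, and define
$$h_t=N^{N-1-t},\qquad M=N^N+1,\qquad v_p(s)=M\tau_p(s)-h_{|s_{-p}|}. \tag{2}$$
At a profile with $t$ ones, the background term has divergence $t\,h_{t-1}-(N-t)h_t$. This is at least $1$ for $t\ge1$, and it equals $-N^N$ for $t=0$. Since $\Lambda_0(0)=1$, part (a) gives
$$\operatorname{div}v(s)\;\ge\;1-M\,\mathbf 1[s\in E_0\cup E_1]\qquad\text{for all }s. \tag{3}$$

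### 4.2 Weighted Congestion Games

In a weighted congestion game, player $p$ has a positive integer weight $w_p$, and each of her strategies is a set of resources. The load of a resource is the total weight of its users. A player pays the sum, over the resources she uses, of that resource's cost function evaluated at its load. Numbers are written in binary.

**Theorem 3.** *Consider weighted congestion games with two strategies per player in which every cost function has the form $a$, $\;a\min\{x,T\}$ or $a\max\{x-T,0\}$, for nonnegative integers $a$ and $T$.*

*(i) The sample CE problem for these games is PPADS-complete.*

*(ii) Every instance of SINK-LABEL can be mapped in polynomial time to such a game in which a designated player plays the label with probability one in every CE.*

Part (ii) applies to any output format from which one can sample or compute a player's marginal. It is also tight: by Theorem 1, finding an action that a player is promised to take in every CE reduces to SINK-LABEL.

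We need two lemmas. The first lets us work with *step costs*, meaning integer-valued step functions that are given by a list of jumps and need not be nonnegative or monotone.

**Lemma 2.** *A two-strategy weighted congestion game with step costs can be converted in polynomial time into a game of the form in Theorem 3 with the same gains.*

*Proof.* On the nonnegative integers, a step function is a constant plus a sum of terms $\kappa\max\{x-T,0\}$ with $T\ge0$, two for each jump. Split each resource into one copy per term, with the same users. Discard the constants, which changes each player's cost by a function of her own action only. Terms with $\kappa\ge0$ already have the required form.

If $\kappa=-a<0$, replace the term by $a\min\{x,T\}$, which exceeds it by $ax$. Let $\lambda_p$, a function of $s_p$, indicate that $p$ uses this resource. The replacement overcharges $p$ by $a\lambda_p\big(w_p+\sum_{q\ne p}w_q\lambda_q\big)$. For each pair $\{p,q\}$, add three resources with cost $ax$ that only $p$ and $q$ can use, according to the indicators
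$$(\lambda_p,\,1-\lambda_q),\qquad(1-\lambda_p,\,\lambda_q),\qquad(1-\lambda_p,\,1-\lambda_q).$$
Together they charge $p$ the amount $aw_q(1-\lambda_p\lambda_q)$ plus a function of $s_p$.

The total change in each player's cost now depends only on her own action. Private resources with nonnegative constant costs make this change equal for her two actions. ∎

All users of a resource pay its cost, whereas a test should affect only one player. The second lemma cancels the effect on the others.

**Lemma 3.** *Fix a player $p$. For each $q\ne p$ fix $\lambda_q\in\{s_q,1-s_q\}$, and put $W=\sum_{q\ne p}w_q\lambda_q$. Let $\mathcal T$ be a finite set of integers such that $W$ never equals $T+w_p$ or $T-w_p$ for any $T\in\mathcal T$. Then for any integer $\kappa$, two resources with step costs add $\kappa\,\mathbf 1[W\in\mathcal T]$ to the gain of $p$ and leave all other players' costs unchanged.*

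*Proof.* Let $g$ equal $\kappa$ on $\mathcal T\cup(\mathcal T+w_p)$ and $0$ elsewhere. By hypothesis, $g(W)=g(W+w_p)=\kappa\,\mathbf 1[W\in\mathcal T]$ at every profile. Create two resources, with costs $-g$ and $g$. Each $q\ne p$ uses both when $\lambda_q=1$, and $p$ uses only the first, when $s_p=1$. Then $q$ pays $\lambda_q\big(g(W)-g(W+w_ps_p)\big)=0$, and $p$ pays $-s_p\,g(W+w_p)$. ∎

*Proof of Theorem 3.* Membership in PPADS is Theorem 1. For hardness, take the searchers of Section 4.1 and add a *reporter* with action $\rho\in\{0,1\}$. We will build a game with the gains
$$\rho\,v_p(s)\ \text{ for searcher }p,\qquad\quad M-\theta(s)-2M^2\,\mathbf 1[s\in E_0]\ \text{ for the reporter}, \tag{4}$$
where $v$ is given by (2) and $0\le\theta(s)\le h_0<M$.

*These gains suffice.* In any CE, (1) gives $\mathbb E[\rho\operatorname{div}v]\le0$. So by (3),
$$\Pr[\rho=1,\ s\in E_0\cup E_1]\;\ge\;\Pr[\rho=1]/M. \tag{5}$$
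Suppose that $V=1$ at all sinks. Then $E_0$ is empty, the reporter's gain is positive, and $\rho=1$ with probability one. By (5), the support contains a profile that encodes a sink. Taking $V\equiv1$ proves (i).

Suppose instead that $V=0$ at all sinks. Then $E_1$ is empty. By (5), the expectation of $\rho$ times the reporter's gain is at most $(M-2M)\Pr[\rho=1]$. By (1) this expectation is nonnegative, so $\Pr[\rho=1]=0$. The two cases together prove (ii).

It remains to realize (4). By Lemma 2 we may use step costs.

*Weights.* Number the rows of $A$ by $0,\dots,R-1$, and let $B=30N$. For an integer $t$ and an integer vector $b$, write
$$\langle t,b\rangle=tB^R+\sum_rb_rB^r .$$
If all $|b_r|\le10N$, this number is at distance less than $B^R/2$ from $tB^R$, and it determines $t$ and $b$ among such pairs. Every vector used below satisfies this bound.

Give searcher $p$ the weight $w_p=\langle1,A_p\rangle>0$, and give the reporter the weight $B^{R+1}$. A set of searchers with indicator vector $\lambda$ then has weight $\langle|\lambda|,A\lambda\rangle$, which is less than $B^{R+1}$. Adding the reporter gives $\langle B+|\lambda|,A\lambda\rangle$.

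*Background.* Create one resource that every player uses under action 1. Its cost is $h_{t-1}$ when the load is at distance less than $B^R/2$ from $(B+t)B^R$, for $t=1,\dots,N$, and is zero otherwise. It contributes $-\rho\,h_{|s_{-p}|}$ to the gain of searcher $p$. It contributes $-\theta(s)$ to the reporter's gain, where $\theta(s)=h_{|s|-1}$ for $s\ne0$ and $\theta(0)=0$.

*Tests.* Consider a test $(p,b,\kappa)$. By Proposition 2(c), the equation $As_{-p}=b$ prescribes values $s_{p^+}=\alpha$ and $s_{p^-}=\beta$. If these are not in $\{0,1\}$, or if some $|b_r|>5N$, then the test never fires and we discard it.

Otherwise, let $\lambda_{p^+}$ be the literal of $s_{p^+}$ that is $0$ at $\alpha$. Let $\lambda_{p^-}$ be the literal of $s_{p^-}$ that is $1$ at $\beta$. For every other player $q\neq p$, including the reporter, let $\lambda_q$ be her action. Write $\lambda$ for the vector of the searchers' literals, with $\lambda_p=0$, and put
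$$b'=b-\alpha A_{p^+}+(1-\beta)A_{p^-}.$$
The vector $b'$ has entry $0$ in the row $s_p-s_{p^+}$ and entry $1$ in the row $s_{p^-}-s_p$. So the equation $A\lambda=b'$ also forces $s_{p^+}=\alpha$ and $s_{p^-}=\beta$, and it is therefore equivalent to $As_{-p}=b$.

Let $\mathcal T=\{\langle B+t,b'\rangle:0\le t\le N\}$. In the notation of Lemma 3, $W=\langle B\rho+|\lambda|,A\lambda\rangle$. Thus $W\in\mathcal T$ exactly when $\rho=1$ and the test fires. For $T\in\mathcal T$, we check the hypothesis of the lemma:

- The number $T+w_p$ has digit $1$ in the row $s_p-s_{p^+}$, where the digit of $W$ is $0$ or $-1$.
- The number $T-w_p$ has digit $2$ in the row $s_{p^-}-s_p$, where the digit of $W$ is $0$ or $1$.

So Lemma 3 adds $M\kappa\rho\,\mathbf 1[As_{-p}=b]$ to the gain of $p$ and affects nobody else.

*Reporter.* Apply Lemma 3 to the reporter with $\lambda=s$, $\kappa=-2M^2$ and
$$\mathcal T=\{\langle t,b^0\rangle:0\le t\le N\}\cap[0,B^{R+1}).$$
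The hypothesis holds because $0\le W<B^{R+1}$. Finally, charge the reporter $M$ for action 0 through a private resource. The gains are now exactly (4). ∎

The theorem is sharp in two respects. Expected utilities are computable in polynomial time if the costs are affine, and also (by dynamic programming) if the weights are written in unary. In both cases the algorithm of Jiang and Leyton-Brown (2015) applies.

The proof also tolerates exponentially small error. Take $V\equiv1$, and suppose that each inequality in (1) is violated by at most $\eta<1/(2N+1)$. Then $\Pr[\rho=0]\le\eta$ and $\mathbb E[\rho\operatorname{div}v]\le2N\eta$, so by (3) the support still contains a sink. The gains have polynomially many bits. Hence $1/\varepsilon$ in Theorem 2 cannot be replaced by $\log(1/\varepsilon)$ unless PPADS can be solved in randomized polynomial time.

### 4.3 Games with Payoffs in $\{0,1\}$

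Large gains can be removed by moving their magnitudes into the multipliers.

**Lemma 4.** *Let $v$ be integer gains with $|v_p|\le2^L$, of which at most $2^K$ are nonzero at any profile. After adding $L(K+1)$ players, there are gains $v'_q\in\{-1,0,1\}$ and multipliers $y_q>0$ such that*
$$\sum_qy_q(1-2s'_q)\,v'_q(s')=\operatorname{div}v(s)$$
*for every extension $s'$ of $s$. The values $v'_q(s')$ are determined by $s'$ and the values $v_p(s)$.*

*Proof.* Let $I$ be a set of players with a common multiplier $y$ and gains bounded by $2^L$. Add $L$ players with actions $\gamma_1,\dots,\gamma_L$. For $p\in I$ define
$$v^{(0)}_p=v_p,\qquad v^{(j)}_p=\big\lfloor(v^{(j-1)}_p+\gamma_j)/2\big\rfloor,\qquad o_{pj}=v^{(j-1)}_p\bmod2 .$$
Then $|v^{(j)}_p|\le2^{L-j}$ and $v^{(j-1)}_p=2v^{(j)}_p+(1-2\gamma_j)o_{pj}$. Therefore
$$\sum_{p\in I}(1-2s_p)v_p=2^L\sum_{p\in I}(1-2s_p)v^{(L)}_p+\sum_{j=1}^L2^{j-1}(1-2\gamma_j)\sum_{p\in I}(1-2s_p)o_{pj}.$$
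Give $p\in I$ the gain $v_p^{(L)}$ and the multiplier $2^Ly$. Give the $j$-th new player the gain $\sum_{p\in I}(1-2s_p)o_{pj}$ and the multiplier $2^{j-1}y$. No gain depends on its owner's action, and the weighted sum is unchanged.

Apply this step once to all the original players, with $y=1$. Since $v_p=0$ implies $o_{pj}=0$, the $L$ new gains are bounded by $2^K$. Now apply the step to each of the $L$ new players alone, with $K$ in place of $L$. All gains then lie in $\{-1,0,1\}$. ∎

Suppose that $v$ is as in Lemma 4 and that $\operatorname{div}v>0$ outside $E_0\cup E_1$, for some sets $E_0,E_1$ of profiles. Define a game $H$ with a reporter $\rho$ and two copies, $c=0,1$, of the players from Lemma 4. Let $s^{(c)}$ be the profile of the original players in copy $c$. The gains in copy $c$ are multiplied by $\mathbf 1[\rho=c]$, and the reporter's gain is
$$\mathbf 1[s^{(0)}\in E_1]-\mathbf 1[s^{(1)}\in E_0].$$
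A player is paid $1$ if she plays 1 when her gain is $1$, or plays 0 when her gain is $-1$. Otherwise she is paid $0$.

**Proposition 3.** *The support of every CE of $H$ contains a profile with $s^{(0)}$ or $s^{(1)}$ in $E_0\cup E_1$. If $E_{1-c}$ is empty, then $\rho=c$ with probability one in every CE.*

*Proof.* Summing the constraints (1) of copy $c$ with the multipliers $y_q$ gives
$$\mathbb E\big[\mathbf 1[\rho=c]\operatorname{div}v(s^{(c)})\big]\le0 .$$
So if $\Pr[\rho=c]>0$, then $\Pr[\rho=c,\ s^{(c)}\in E_0\cup E_1]>0$. This proves the first claim.

If $E_0$ is empty, the reporter's gain is never negative. If also $\Pr[\rho=0]>0$, then with positive probability $\rho=0$ and her gain is $1$, contradicting (1). The case where $E_1$ is empty is symmetric. ∎

**Boolean games.** In a Boolean game (Bonzon et al., 2006), each player controls propositional variables and is paid $1$ exactly when her goal formula is true. We allow one variable per player.

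**Theorem 4.** *Both parts of Theorem 3 hold for Boolean games with one variable per player.*

*Proof.* Membership is Theorem 1. For hardness, apply Proposition 3 to the gains (2), using (3). In Lemma 4 we have $v_p^{(j)}=\lfloor(v_p+\sum_{l\le j}2^{l-1}\gamma_l)/2^j\rfloor$. So each payoff of $H$ is obtained from the profile by a constant number of layers of iterated addition, comparison and bit selection, on integers of polynomial length. These operations have logarithmic-depth circuits that can be built in polynomial time. Unfolding the circuits gives goal formulas of polynomial size. ∎

**Games given by payoff queries.** A query names a pure profile and returns all players' payoffs there.

**Theorem 5.** *Suppose that a randomized algorithm, on every $n$-player two-action game with payoffs in $\{0,1\}$, outputs an exact CE with probability at least $2/3$. Then it makes $2^{\Omega(n)}$ queries in the worst case. This holds whatever the size and format of the output.*

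*Proof.* Arrange the strings of $\{0,1\}^k$ in a uniformly random line that starts at $0$. Let $z$ be the last string, and give it a uniformly random label $c$. A *line query* to a string returns its neighbors on the line, and also returns $c$ if the string is $z$.

We define a flow on the hypercube $\{0,1\}^k\times\{0,1\}^k$. For each step $x\to x'$ of the line, send $4^k$ units from $(x,x)$ to $(x,x')$ and then on to $(x',x')$, flipping the differing bits from left to right. Also fix a Hamiltonian path $q_0=(0,0),q_1,\dots,q_{4^k-1}$, and send $4^k-t$ units from $q_t$ to $q_{t-1}$ for each $t\ge1$. The net outflow is $1$ at every vertex except $(z,z)$.

A vertex $(a,b)$ can lie only on the first leg of the step leaving $a$ and on the second leg of the step entering $b$. So at most six of its edges carry flow, and two line queries determine these flows. Each edge lies on at most one leg, so it carries at most $2^{2k+1}$ units.

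Take this flow as the gains $v$, with $E_c=\{(z,z)\}$ and $E_{1-c}=\emptyset$, and form $H$ with $L=2k+1$ and $K=3$. This game has $20k+9$ players, and other values of $n$ are reached by adding dummy players. Four line queries answer one payoff query. By Proposition 3, any CE of $H$ determines $c$.

Suppose that $j$ line queries have all missed $z$. Their answers join the strings into at least $2^k-2j$ segments. Conditional on these answers, the segments after the first one appear in uniformly random order. So the next query hits $z$ with probability at most $1/(2^k-2j-1)$. For $k\ge3$, an algorithm making at most $2^k/10$ line queries therefore hits $z$ with probability less than $1/6$. If it misses $z$, its view is independent of $c$. It thus determines $c$ with probability less than $7/12<2/3$. Hence more than $2^k/40$ payoff queries are needed. ∎

By Markov's inequality, the same argument bounds the expected number of queries.

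## 5 Conclusion and Open Problems

For games of polynomial type, satisfying the incentive constraints exactly is a PPADS-complete task, and the hardness is already present in weighted congestion games and Boolean games. The polynomial expectation property therefore cannot be dropped from the known exact algorithms unless PPADS is tractable. It can be dropped if each constraint is relaxed by a small relative error. Several questions remain.

**Implicit outputs.** For mixtures of product distributions and for samplers, we proved hardness for SINK-LABEL and not for SINK. We do not know whether these versions of the problem are PPAD-hard.

**Other representations.** Our congestion games use both convex and concave costs, and it is open whether convex costs suffice. For potential games, a pure Nash equilibrium is a CE, so the sample CE problem lies in $\mathrm{PLS}\cap\mathrm{PPADS}$. We do not know whether it is complete for that class.

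**Dynamics.** The algorithm of Theorem 2 is centralized. Can uncoupled learning dynamics reach an $\varepsilon$-relative CE in a number of rounds polynomial in $n$, $m$, $1/\varepsilon$ and the bit length of the payoffs?

## References

Anagnostides, I., Daskalakis, C., Farina, G., Golowich, N., Sandholm, T., & Zhang, B. H. (2026a). On the complexity of correlated equilibria beyond normal-form games. arXiv:2605.17665.

Anagnostides, I., Daskalakis, C., Farina, G., Golowich, N., Sandholm, T., & Zhang, B. H. (2026b). Fixed sets and the hardness of computing correlated equilibria. arXiv:2610.28141.

Aumann, R. (1974). Subjectivity and correlation in randomized strategies. *Journal of Mathematical Economics*, 1.

Babichenko, Y., & Barman, S. (2015). Query complexity of correlated equilibrium. *ACM Transactions on Economics and Computation*, 3.

Beame, P., Cook, S., Edmonds, J., Impagliazzo, R., & Pitassi, T. (1998). The relative complexity of NP search problems. *Journal of Computer and System Sciences*, 57.

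Bennett, C. H. (1973). Logical reversibility of computation. *IBM Journal of Research and Development*, 17.

Bitansky, N., Paneth, O., & Rosen, A. (2015). On the cryptographic hardness of finding a Nash equilibrium. *FOCS*.

Bonzon, E., Lagasquie-Schiex, M.-C., Lang, J., & Zanuttini, B. (2006). Boolean games revisited. *ECAI*.

Buss, S. R., & Johnson, A. S. (2012). Propositional proofs and reductions between NP search problems. *Annals of Pure and Applied Logic*, 163.

Etessami, K., & Yannakakis, M. (2010). On the complexity of Nash equilibria and other fixed points. *SIAM Journal on Computing*, 39.

Grötschel, M., Lovász, L., & Schrijver, A. (1988). *Geometric Algorithms and Combinatorial Optimization*. Springer.

Hart, S., & Mas-Colell, A. (2000). A simple adaptive procedure leading to correlated equilibrium. *Econometrica*, 68.

Hart, S., & Nisan, N. (2018). The query complexity of correlated equilibria. *Games and Economic Behavior*, 108. arXiv:1305.4874.

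Hart, S., & Schmeidler, D. (1989). Existence of correlated equilibria. *Mathematics of Operations Research*, 14.

Jiang, A. X., & Leyton-Brown, K. (2011). A general framework for computing optimal correlated equilibria in compact games. arXiv:1109.6064.

Jiang, A. X., & Leyton-Brown, K. (2015). Polynomial-time computation of exact correlated equilibrium in compact games. *Games and Economic Behavior*, 91.

Karp, R. M. (1972). Reducibility among combinatorial problems. In *Complexity of Computer Computations*. Plenum.

Kontogiannis, A., Panageas, I., Pollatos, V., & Yan, J. (2026). Finding a positive index Nash equilibrium is PPADS-complete. arXiv:2609.23879.

Papadimitriou, C. H. (1994). On the complexity of the parity argument and other inefficient proofs of existence. *Journal of Computer and System Sciences*, 48.

Papadimitriou, C. H., & Roughgarden, T. (2008). Computing correlated equilibria in multi-player games. *Journal of the ACM*, 55.

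## A Proof of Proposition 2

For functions $f,g$ on profiles, write $f\equiv g$ when we have constructed a list of tests with divergence $f-g$. Lists can be negated and concatenated, so $\equiv$ is symmetric, transitive and compatible with sums and differences. The single test $(p,b,1)$ gives
$$(1-s_p)\Lambda_b\;\equiv\;s_p\Lambda_{b+A_p}. \tag{6}$$
The plan is to use (6) to carry out a reversible computation on all inputs at once. Divergences add, so the routes taken by different inputs need not be disjoint.

**Programs.** We compute on Boolean variables $z_1,z_2,\dots$ with three kinds of instruction. Each is a linear equation that determines its outputs $\omega,\omega'$ from its inputs $\alpha,\alpha'$:
$$\omega-\alpha=0,\qquad\omega+\alpha=1,\qquad2\omega+\omega'-\alpha-\alpha'=0 .$$
These implement copying, negation and conjunction, so they can simulate any circuit.

A *program* with input register $X$ is a sequence of instructions. Each instruction reads variables that are in $X$ or were written earlier, and writes variables that are neither. We identify a program with a system of equations: those of its instructions, together with $z_j=0$ for every variable that is neither in $X$ nor written. This system has exactly one solution for each value of $X$. Let $\emptyset_X$ denote the empty program with input $X$.

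Fix disjoint $k$-bit registers $X,Y$ and three blocks of instructions with disjoint work variables:

- SUC reads $X$ and leaves $\mathrm{suc}(X)$ in work variables $X'$.
- PRE reads $Y$ and leaves $\mathrm{pre}(Y)$ in work variables $Y'$.
- CHECK computes the bits $e=\mathbf 1[X'\ne Y\text{ or }Y'\ne X]$ and $d=V(X)$.

We use four programs:

- $\Pi_1$, with input $X$: SUC; copy $X'$ to $Y$; PRE; CHECK.
- $\Pi_2$, with input $Y$: PRE; copy $Y'$ to $X$; SUC; CHECK.
- $\Pi_3$, with input $X$: copy $X$ to $Y$.
- $\Pi_4$, with input $Y$: copy $Y$ to $X$.

**The matrix.** Let $\ell_1,\dots,\ell_F$ list the left-hand sides of all these instructions and all the coordinate forms $z_j$. Each form has coefficients in $[-2,2]$ and values in $[-2,3]$. The players are the variables $z_j$ together with slack players $\sigma_{r,t}$, for $r\le F$ and $-5\le t\le5$. For each $r$, the matrix $A$ has the two rows
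$$\mathrm{count}_r=\sum_t\sigma_{r,t},\qquad\mathrm{value}_r=\ell_r(z)-\sum_tt\,\sigma_{r,t}.$$

Let $\Phi\subseteq\{1,\dots,F\}$, and let $\beta\in\mathbb Z^F$ satisfy $|\beta_r|\le2$ for $r\notin\Phi$. Write $[\Phi,\beta]$ for the function $\Lambda_b$ that requires $\mathrm{count}_r=\mathbf 1[r\notin\Phi]$ and $\mathrm{value}_r=\beta_r$ for every $r$.

The profiles meeting these requirements correspond one-to-one to the solutions $z$ of the system $\{\ell_r(z)=\beta_r:r\in\Phi\}$. Indeed, for $r\in\Phi$ no slack player $\sigma_{r,t}$ plays 1. For $r\notin\Phi$ exactly one does, namely the one with $t=\ell_r(z)-\beta_r$. For a system $\mathcal C$ of this kind, write $[\mathcal C]$ for the function in which $\beta_r=0$ for all $r\notin\Phi$. If $\mathcal C$ has no solution, then $[\mathcal C]$ is identically zero.

**Step 1: splitting.** For $r\notin\Phi$,
$$[\Phi,\beta]\;\equiv\;\sum_{t=-2}^{3}\,[\Phi\cup\{r\},\ \beta\text{ with }\beta_r\text{ replaced by }t].$$
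To see this, apply (6) to the $t$-th term and the player $\sigma_{r,t-\beta_r}$. That player plays 0 wherever the term is nonzero, so the term is equivalent to $\sigma_{r,t-\beta_r}[\Phi,\beta]$. These functions sum to $[\Phi,\beta]$.

The right-hand side does not depend on $\beta_r$. So splitting and then reversing the split resets $\beta_r$ to $0$, for any $r\notin\Phi$.

**Step 2: systems with the same solutions.** If $\mathcal C$ and $\mathcal C'$ have the same solutions, then $[\mathcal C]\equiv[\mathcal C']$.

If the two systems assign different values to a common form, both functions are zero. Otherwise, split $[\mathcal C]$ successively on the forms that occur only in $\mathcal C'$. Each time, every term vanishes except the one with the value prescribed by $\mathcal C'$. Thus $[\mathcal C]\equiv[\mathcal C\cup\mathcal C']$, and the same holds for $\mathcal C'$.

**Step 3: setting a variable.** Suppose that $\mathcal C$ contains $z_j=0$ and that $z_j$ occurs in no other equation of $\mathcal C$. Let $\mathcal C'$ have $z_j=1$ instead. Then $[\mathcal C]\equiv[\mathcal C']$.

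Apply (6) to the player $z_j$. This adds to each $\beta_r$ the coefficient of $z_j$ in $\ell_r$. Inside $\Phi$, only the equation for $z_j$ changes, and it makes the factors $1-z_j$ and $z_j$ in (6) redundant. Outside $\Phi$, the new entries have absolute value at most 2, and Step 1 resets them.

**Step 4: running a program.** Each of our programs $\Pi$, with input $X$ say, satisfies $[\Pi]\equiv[\emptyset_X]$.

It suffices to compare a program $\Pi$ with the program $\Pi'$ obtained by appending one instruction. Split both on the coordinate forms of that instruction's inputs, leaving at most four terms each. For fixed inputs, the instruction's outputs are known constants. In $\Pi$ they occur only in the equations that set them to zero. Use Step 3 to set those that should be 1. The resulting system has the same solutions as the corresponding term of $\Pi'$, so Step 2 applies. Each instruction costs $O(F)$ tests.

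**From sources to sinks.** The systems $\Pi_3$ and $\Pi_4$ have the same solutions. Hence
$$[\Pi_2]\equiv[\emptyset_Y]\equiv[\Pi_4]\equiv[\Pi_3]\equiv[\emptyset_X]\equiv[\Pi_1].$$
Split both ends on $e$. The systems $(\Pi_1,e=0)$ and $(\Pi_2,e=0)$ have the same solutions, because each says that all three blocks are computed correctly, that $X'=Y$ and that $Y'=X$. Cancel these terms by Step 2, and split the remaining term of $\Pi_1$ on $d$. This gives a polynomial-size list of tests with divergence
$$[\Pi_2,\,e=1]\;-\;[\Pi_1,\,e=1,\,d=0]\;-\;[\Pi_1,\,e=1,\,d=1]. \tag{7}$$

In a solution of $(\Pi_1,e=1,d=c)$ we have $\mathrm{pre}(\mathrm{suc}(X))\ne X$ and $V(X)=c$. This is part (b). Running $\Pi_2$ on $Y=0$ gives $X=0$ and $X'=\mathrm{suc}(0)\ne Y$, so $e=1$. We can therefore compute a profile $s^\circ$ at which the first term of (7) equals 1.

**Normalization.** Swap the names of the two actions of every player with $s^\circ_p=1$. This negates the corresponding columns of $A$ and shifts all right-hand sides. Tests remain tests, with $\kappa$ negated for the renamed players. Each function $\Lambda_b$ becomes $\Lambda_{b-As^\circ}$, so (7) takes the form in part (a). The three right-hand sides in (7) were distinct 0/1 vectors, so $b^0$ and $b^1$ are distinct and have entries in $\{0,\pm1\}$.

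To obtain part (c), replace each player $p$ by three copies $p_0,p_1,p_2$. In the existing rows, give $p_0$ the column $A_p$ and give the other two copies zero columns. Add the rows
$$s_{p_0}-s_{p_1},\qquad s_{p_1}-s_{p_2},\qquad s_{p_2}-s_{p_0},$$
and extend $b^0$ and $b^1$ by zeros.

Replace each test $(p,b,\kappa)$ by three tests with the same $\kappa$, one for each step of $000\to100\to110\to111$ on the copies of $p$. Each of the three requires that every other triple be constant, that the other triples satisfy the old condition $As_{-p}=b$, and that the two non-moving copies of $p$ have the values shown. This is a valid test, because the two new rows containing the moving copy reveal the values of the other two copies.

The three divergences telescope. Their sum equals the old test's divergence on profiles in which every triple is constant, and it is zero elsewhere. So (a) and (b) are preserved, and (c) holds with $p_i^{\pm}=p_{(i\pm1)\bmod3}$. ∎
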